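\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Area estimates for symmetric minimal surfaces in $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed embedded minimal surface in $S^3$ of genus $g \geq 2$ with $p$ symmetries has area at most $C g^{3/2}/p$. When $p$ is comparable to $g$, this gives the optimal growth rate $\sqrt{g}$. As an application, we determine which lens spaces of large order contain an embedded minimal surface of genus two.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the problem of bounding the area of a closed embedded minimal surface $M$ in the unit sphere $S^3$ in terms of its genus $g$. The eigenvalue estimate of Choi and Wang \cite{Choi-Wang} and the inequality of Yang and Yau \cite{Yang-Yau} give $|M| \leq 8\pi(g+1)$. On the other hand, Lawson's surfaces $\xi_{m,m}$ (see \cite{Lawson}) have area of order $\sqrt{g}$. We close this gap for surfaces whose symmetry group has order comparable to the genus.

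\begin{theorem}
\label{main.thm}
Let $M$ be a closed embedded minimal surface in $S^3$ of genus $g \geq 2$ which is invariant under a finite group $\Gamma \subset O(4)$. Then
\[|M| \leq C \, \frac{g^{3/2}}{|\Gamma|},\]
where $C$ is an absolute constant. In particular, $|M| \leq C \kappa \sqrt{g}$ if $g \leq \kappa \, |\Gamma|$.
\end{theorem}

If a single symmetry is close enough to the identity, we obtain a bound which is sharp in both the genus and the displacement.

\begin{theorem}
\label{second.thm}
There exist absolute constants $c,C>0$ with the following property. Let $M$ be a closed embedded minimal surface in $S^3$ of genus $g \geq 2$. Suppose that $M$ is invariant under a nontrivial isometry which moves each point of $S^3$ by at most $\varepsilon$, where $\varepsilon \leq c/\sqrt{g}$. Then $|M| \leq C \varepsilon g$.
\end{theorem}

The Lawson surfaces attain both bounds up to a constant factor. The hypothesis $g \leq \kappa \, |\Gamma|$ holds with a fixed $\kappa$ for all Lawson surfaces, for the doublings of Kapouleas and Yang \cite{Kapouleas-Yang}, and for the lifts of surfaces of bounded genus in spherical space forms.

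\begin{corollary}
\label{space.forms}
Let $\Sigma$ be a closed embedded minimal surface with Euler characteristic $\chi<0$ in a three-dimensional spherical space form whose fundamental group has order $p$. Then $|\Sigma| \leq C \, |\chi|^{3/2} \, p^{-1/2}$. If the space form is the lens space $L(p,1)$ and $p \geq C \, |\chi|$, then $|\Sigma| \leq C \, |\chi|/p$.
\end{corollary}

As far as we know, the upper bounds in the literature are all linear in the genus. The constant in the Yang--Yau inequality has been improved (see \cite{Karpukhin-Vinokurov}), and Caniato \cite{Caniato} recently bounded the area linearly by the Morse index. In the setting of Corollary \ref{space.forms}, these estimates give no decay in $p$. We do not know whether $|M| \leq C\sqrt{g}$ holds without any symmetry assumption.

Ketover \cite{Ketover} constructed an embedded minimal surface of genus two in every round lens space $L(p,q)$ with $q \not\equiv \pm 1 \pmod p$. He also proved a partial converse: for large $p$, the space $L(p,1)$ contains no such surface of area less than $4\pi^2/p$. Using Theorem \ref{second.thm}, we remove the restriction on the area.

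\begin{corollary}
\label{genus.two}
If $p$ is sufficiently large, then $L(p,q)$ contains a closed orientable embedded minimal surface of genus two if and only if $q \not\equiv \pm 1 \pmod p$.
\end{corollary}

Both theorems are proved by comparing $M$ with its image under a symmetry $\varphi$ of small displacement $\varepsilon$. Outside a set of area $O(g\varepsilon^2)$, the surface consists of sheets which are almost flat at scale $\varepsilon$. By embeddedness, $\varphi$ either slides such a sheet along itself or pushes it to one side. The sheets of the first kind are controlled by the Choi--Wang estimate and a count of short loops (see Proposition \ref{thin.part}). The sheets of the second kind have a preferred normal, and we count them by means of Stokes' theorem (see Lemma \ref{oscillation} and Lemma \ref{mean}). This leads to two area estimates for lattices of symmetries (see Proposition \ref{second.minimum} and Proposition \ref{first.minimum}). Jordan's theorem reduces Theorem \ref{main.thm} to that case.

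\section{The curvature scale and the thin part}

In Sections 2--4, $M$ is a closed embedded minimal surface in $S^3$ of genus $g \geq 2$. It is orientable, and it is connected by Frankel's theorem \cite{Frankel}. We write $d$ and $U(y,s)$ for the distance and the open balls in $S^3$, and $d_M$ and $B(x,s)$ for their intrinsic counterparts on $M$. The letters $c$ and $C$ stand for positive absolute constants.

The theorem of Choi and Wang \cite{Choi-Wang} states that
\begin{equation}
\label{poincare}
\int_M (f-\bar{f})^2 \leq \int_M |\nabla^M f|^2
\end{equation}
for every Lipschitz function $f$ with mean value $\bar{f}$. The Gauss curvature of $M$ is $K = 1-\frac{1}{2} |A|^2$. Hence, the linear area bound and the Gauss--Bonnet theorem give
\begin{equation}
\label{linear}
|M| + \int_M |A|^2 \leq Cg.
\end{equation}
Since $M$ spans $\mathbb{R}^4$, its symmetries act faithfully on it. By Hurwitz's theorem, there are at most $168(g-1)$ of them.

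We begin with an estimate of Fiala--Hartman type (cf. \cite{Hartman}).

\begin{lemma}
\label{tube}
If $X \subset M$ is finite and $s>0$, then the set $\{d_M(\cdot,X) \leq s\}$ has area at most $C \, (\# X + g) \, s^2$.
\end{lemma}

\textbf{Proof.}
Follow a unit speed geodesic from a point of $X$ up to the last time $\ell \leq s$ at which it realizes the distance from $X$. The Jacobian $J$ of polar coordinates is positive on $(0,\ell)$ and satisfies $J'' \leq \frac{1}{2} |A|^2 J$, $J(0)=0$, and $J'(0)=1$. Therefore,
\[\int_0^\ell J \leq \frac{s^2}{2} \, \Big ( 1 + \frac{1}{2} \int_0^\ell |A|^2 \, J \Big ).\]
These open segments are disjoint and cover the set in question up to measure zero. Integrating over all of them and using (\ref{linear}) gives the assertion. \\

\begin{definition}
The curvature scale $\rho(x)$ is the largest $s \in (0,1]$ such that $|A| \leq s^{-1}$ on $B(x,s)$.
\end{definition}

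The function $\rho$ is $1$-Lipschitz and invariant under all symmetries of $M$.

\begin{lemma}
\label{curved.part}
For $s \in (0,1]$, the set $\{\rho<s\}$ is covered by at most $Cg$ intrinsic balls of radius $3s$, and its area is at most $Cgs^2$.
\end{lemma}

\textbf{Proof.}
We use the point selection argument of Choi and Schoen \cite{Choi-Schoen}. Suppose that $|A(z)| > s^{-1}$. Let $z'$ maximize $(s-d_M(z,\cdot)) \, |A|$ on $B(z,s)$, and put $a = |A(z')|$. Then $a \geq 1$, and $|A| \leq 2a$ on $B(z',\frac{1}{2a}) \subset B(z,s)$. Interior estimates give $|A| \geq \frac{a}{2}$ on $B(z',\frac{c}{a})$, so $\int_{B(z,s)} |A|^2 \geq c$. By (\ref{linear}), a maximal $2s$-separated subset $X$ of $\{|A|>s^{-1}\}$ has at most $Cg$ elements. Each point of $\{\rho<s\}$ has distance less than $3s$ from $X$, and Lemma \ref{tube} applies. \\

\begin{proposition}
\label{thin.part}
Let $G$ be a group of symmetries which preserve the orientation of $M$. For $s \in (0,1]$, let $T_s$ be the set of all $x \in M$ such that $d_M(x,\varphi x) \leq s$ for some nontrivial $\varphi \in G$. Then
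\[|T_s| \leq \frac{1}{4} \, |M| + Cgs.\]
\end{proposition}

\textbf{Proof.}
Let $p=|G|$. The quotient $Q = M/G$ is a closed orientable surface with a length metric $d_Q$. Let $h$ be its genus, let $b$ be the number of branch points, and let $Q^\circ$ be their complement. The Riemann--Hurwitz formula gives $2g-2 \geq p \, (2h-2+\frac{b}{2})$. Since $p \leq Cg$, we obtain $h+b \leq Cg/p$.

Fix $o \in Q$, and regard $f = d_Q(o,\cdot)$ as a function on both $Q$ and $M$. We claim that
\begin{equation}
\label{layer}
|T_s \cap \{t \leq f \leq t+s\}| \leq Cgs^2
\end{equation}
for all $t$. Let $x_1,\dots,x_m$ be a maximal $20s$-separated subset of the image of this set in $Q$. Some lift of $x_i$ is joined to its image under a nontrivial element of $G$ by a path of length at most $s$. After a small perturbation, this path projects to a loop in general position in $Q^\circ$ whose lift is not closed. The loop is therefore non-contractible in $Q^\circ$. Splitting it at its double points, we find a simple closed curve $\gamma_i$ which is non-contractible in $Q^\circ$ and stays within distance $3s$ of $x_i$. The curves $\gamma_i$ have mutual distance at least $14s$, and $t-3s \leq f \leq t+4s$ on each of them.

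Suppose that six of these curves are isotopic in $Q^\circ$. Then they are parallel circles in an embedded annulus, and we label them $\gamma_1,\dots,\gamma_6$ in consecutive order. Reversing the order if necessary, we may assume that $o$ lies outside the closed annulus between $\gamma_1$ and $\gamma_3$. A shortest path from $o$ to a point $z \in \gamma_2$ then passes through a point $z' \in \gamma_1 \cup \gamma_3$. This gives $14s \leq d_Q(z,z') = f(z)-f(z') \leq 7s$, which is impossible.

Disjoint non-contractible simple closed curves in $Q^\circ$ represent at most $3h+2b$ isotopy classes. Hence $m \leq Cg/p$, and the points $x_i$ have at most $Cg$ preimages in $M$. Now (\ref{layer}) follows from Lemma \ref{tube}.

By (\ref{poincare}), the set $\{|f-\bar{f}|>2\}$ has area at most $\frac{1}{4} |M|$. The remainder of $T_s$ is covered by at most $5/s$ of the sets in (\ref{layer}). This proves Proposition \ref{thin.part}. \\

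\section{Counting displaced sheets}

We view $S^3$ as a subset of $\mathbb{C}^2$. For $v = (v^1,v^2) \in \mathbb{R}^2$, we put
\[\varphi_v(z_1,z_2) = (e^{iv^1} z_1,e^{iv^2} z_2).\]
These isometries form a torus $T^2$, and $d(y,\varphi_v y) \leq |v|$ for all $y$.

We fix a large absolute constant $L$ and assume that $0 < \varepsilon \leq L^{-2}$. If $\rho(x) > L\varepsilon$, then $B(x,\sqrt{L} \, \varepsilon)$ is almost flat: in normal coordinates at $x$, it is a graph with slope $O(L^{-1/2})$ and with curvature at most $(L\varepsilon)^{-1}$. We write $E = \{\rho<4L\varepsilon\}$. By Lemma \ref{curved.part}, $|E| \leq Cg\varepsilon^2$.

In this section, $\varphi = \varphi_v$ is a symmetry of $M$ with $|v| \leq \varepsilon$. Let
\[F = \{x \in M: \rho(x)>L\varepsilon, \ \varphi x \notin B(x,100\varepsilon)\}.\]
If $\rho(x)>L\varepsilon$ and $d_M(x,\varphi x) \leq 100\varepsilon$, then almost flatness gives $d_M(x,\varphi x) \leq 2\varepsilon$. Thus $F$ is open and closed in $\{\rho>L\varepsilon\}$. For $x \in F$, the disk $B(x,100\varepsilon)$ divides $U(x,40\varepsilon)$ into two parts. We let $\nu_+(x)$ be the unit normal which points to the part containing $\varphi x$. This normal field is continuous on $F$ and invariant under $\varphi$.

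\begin{definition}
A sheet at $y \in S^3$ is a connected component of $M \cap U(y,20\varepsilon)$ which meets $U(y,4\varepsilon)$ and on which $\rho>L\varepsilon$. A sheet is called good if $\rho>3L\varepsilon$ on it. For $y \notin M$, we denote by $\mu(y) = \mu_v(y)$ the number of good sheets at $y$ which separate $y$ from $\varphi y$ in $U(y,20\varepsilon)$.
\end{definition}

Each sheet is an almost flat disk of area at least $\varepsilon^2$, and it divides $U(y,20\varepsilon)$ into two parts. If $x \in U(y,4\varepsilon)$ and $\rho(x)>2L\varepsilon$, then $x$ lies on a sheet at $y$, and this sheet is contained in $B(x,25\varepsilon)$. A sheet which is not good is contained in $E$. For a sheet $S \subset F$, we write $1_S^+$ for the indicator function of the part to which $\nu_+$ points. The function $\mu$ is invariant under all symmetries of $M$ in $T^2$, since they commute with $\varphi$.

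\begin{lemma}
\label{sign}
For $y \notin M$, we have
\[\mu(y) = \sum_S \big ( 1_S^+(\varphi y) - 1_S^+(y) \big ),\]
where $S$ runs over the good sheets at $y$ which are contained in $F$.
\end{lemma}

\textbf{Proof.}
Let $S$ be a sheet at $y$ which separates $y$ from $\varphi y$, and let $x$ be the point of $S$ closest to $y$. Let $u$ be the signed distance from $B(x,100\varepsilon)$ in $U(x,40\varepsilon)$, with the sign chosen so that $u(y) < 0 < u(\varphi y)$. The gradient of $u$ is almost constant, and $\varphi$ is close to the identity in $O(4)$. Hence $u \circ \varphi$ increases along the normal segment from $y$ to $x$, and so $u(\varphi x)>0$. This means that $x \in F$ and $\nu_+(x) = \nabla u(x)$. Thus $S \subset F$ and $1_S^+(\varphi y) - 1_S^+(y) = 1$. The sheets which do not separate $y$ from $\varphi y$ contribute nothing to either side. \\

\begin{lemma}
\label{oscillation}
If $y,y' \notin M$ and $d(y,y') \leq \varepsilon$, then
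\[|\mu(y)-\mu(y')| \leq 4\varepsilon^{-2} \, |E \cap U(y,20\varepsilon)|.\]
\end{lemma}

\textbf{Proof.}
Consider points $z,z' \in U(y,3\varepsilon) \setminus M$ with $d(z,z') \leq \varepsilon$. Let $\alpha(z,z')$ be the sum of $1_S^+(z') - 1_S^+(z)$ over the good sheets $S \subset F$ at $z$. Let $\alpha_0(z,z')$ be the same sum over the good sheets $S \subset F$ at $y$.

A nonzero term in either sum comes from a sheet which meets the segment from $z$ to $z'$ at a point $x \in F$ with $\rho(x)>3L\varepsilon$. The point $x$ lies on a sheet at $z$ and on a sheet at $y$. Both are pieces of the almost flat disk $B(x,25\varepsilon)$, so each determines the other. They make the same contribution unless $\rho \leq 3L\varepsilon$ somewhere on this disk, and in that case the sheet at $y$ is contained in $E$. Since the sheets at $y$ are disjoint and have area at least $\varepsilon^2$, we obtain
\begin{equation}
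\label{comparison}
|\alpha(z,z') - \alpha_0(z,z')| \leq \varepsilon^{-2} \, |E \cap U(y,20\varepsilon)|.
\end{equation}
The definition of $\alpha_0$ gives
\[\alpha_0(y,y') + \alpha_0(y',\varphi y') = \alpha_0(y,\varphi y) + \alpha_0(\varphi y,\varphi y').\]
By symmetry, $\alpha(\varphi y,\varphi y') = \alpha(y,y')$. By Lemma \ref{sign}, $\alpha(y,\varphi y) = \mu(y)$ and $\alpha(y',\varphi y') = \mu(y')$. Applying (\ref{comparison}) four times proves Lemma \ref{oscillation}. \\

\begin{lemma}
\label{mean}
We have $\int_{S^3} \mu \leq Cg\varepsilon^2$.
\end{lemma}

\textbf{Proof.}
Define $\zeta = \min \{1,(\frac{\rho}{L\varepsilon}-2)_+\}$ on $F$ and $\zeta=0$ on $M \setminus F$. This function is Lipschitz, and $\int_M |\nabla^M \zeta| \leq Cg\varepsilon$ by Lemma \ref{curved.part}. Let $V$ be the Killing field which generates the flow $\varphi_{tv}$. Then $|V| \leq \varepsilon$.

By Sard's theorem, the arc $t \mapsto \varphi_{tv} y$, $t \in [0,1]$, is transversal to $M$ for almost every $y$. Let $I(y)$ be the sum of $\zeta \, \text{\rm sign} \langle V,\nu_+ \rangle$ over its crossings with $F$, and let $I'(y)$ be the number of its crossings with $E$. By Lemma \ref{sign}, the good sheets at $y$ contribute exactly $\mu(y)$ to $I(y)$. All other crossings with $\zeta>0$ lie in $E$. Hence $\mu \leq I+I'$. The map $(x,t) \mapsto \varphi_{-tv} x$ on $M \times [0,1]$ has Jacobian $|\langle V,\nu \rangle|$, so the area formula yields
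\[\int_{S^3} \mu \leq \int_F \zeta \, \langle V,\nu_+ \rangle + \varepsilon \, |E|.\]
Since $V$ is divergence free and $H^2(S^3)=0$, we can write $\iota_V \text{\rm vol} = d\beta$. The one-form $\beta$ may be chosen to depend linearly on $v$, so that $|\beta| \leq C\varepsilon$. Orienting $F$ by $\nu_+$ and using Stokes' theorem, we find
\[\int_F \zeta \, \langle V,\nu_+ \rangle = -\int_F d\zeta \wedge \beta \leq Cg\varepsilon^2.\]
This proves Lemma \ref{mean}. \\

\section{Two area estimates for lattices of symmetries}

Let $G \subset T^2$ be a group of symmetries of $M$ of order $p$. The lattice $\Lambda = \{v \in \mathbb{R}^2: \varphi_v \in G\}$ contains $2\pi\mathbb{Z}^2$ and has covolume $4\pi^2/p$. Its successive minima $\ell_1 \leq \ell_2$ satisfy
\begin{equation}
\label{minima}
\frac{c}{p} \leq \ell_1 \ell_2 \leq \frac{C}{p}.
\end{equation}
Each point of $\mathbb{R}^2$ lies within distance $\ell_2$ of $\Lambda$. Consequently, any disk of radius $R \geq 2\ell_2$ contains between $cpR^2$ and $CpR^2$ lattice points.

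We write points of $S^3$ as $(\cos r \, e^{i\theta^1},\sin r \, e^{i\theta^2})$, so that $G$ acts by translations in $\theta$. The monotonicity formula gives $|M \cap U(y,s)| \leq Cs^2 \, |M|$. Therefore,
\begin{equation}
\label{near.circle}
|M \cap \{d(\cdot,O) \leq s\}| \leq Cs \, |M|
\end{equation}
for every great circle $O$. For $j=1,2,3$, let $\Omega_j = \{jr_0 < r < \frac{\pi}{2}-jr_0\}$. By (\ref{near.circle}), we can choose an absolute constant $r_0>0$, independent of $L$, such that
\begin{equation}
\label{outside}
|M \setminus \Omega_3| \leq \frac{1}{4} \, |M|.
\end{equation}
On $\Omega_1$, the round metric is uniformly equivalent to $dr^2+|d\theta|^2$. The two estimates below have the form $|M| \leq Cg\varepsilon$. In view of (\ref{linear}), we may assume in their proofs that $\varepsilon$ is smaller than any given absolute constant.

\begin{proposition}
\label{second.minimum}
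We have $|M| \leq Cg\ell_2$.
\end{proposition}

\textbf{Proof.}
Let $\varepsilon = 10\ell_2$. By (\ref{minima}) and Hurwitz's theorem, $g\varepsilon^2 \geq c$. By a column, we mean a subset $Z$ of $\Omega_1$ on which $\theta$ stays in a disk of radius $C\varepsilon$. The $p$ translates of a column cover each point at most $Cp\varepsilon^2$ times. Hence
\begin{equation}
\label{column}
\int_{M \cap Z} u \leq C\varepsilon^2 \int_M u
\end{equation}
for every $G$-invariant function $u \geq 0$.

\textit{Step 1.} We show that
\begin{equation}
\label{sup.mu}
\mu_v(y) \leq Cg\varepsilon^2
\end{equation}
for all $y \in \Omega_2 \setminus M$ and all $v \in \Lambda$ with $|v| \leq \varepsilon$. By Lemma \ref{mean}, this holds at some point $y' \in \Omega_2 \setminus M$. Since $\mu_v$ is $G$-invariant, we may assume that $|\theta(y')-\theta(y)| \leq \varepsilon$. Join $y$ to $y'$ by a chain of points $y_i \notin M$ with steps of length at most $\varepsilon$, such that the balls $U(y_i,20\varepsilon)$ have bounded overlap and lie in a column $Z$. Lemma \ref{oscillation} and (\ref{column}) give
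\[|\mu_v(y)-\mu_v(y')| \leq C\varepsilon^{-2} \, |E \cap Z| \leq C \, |E| \leq Cg\varepsilon^2.\]
This proves (\ref{sup.mu}).

\textit{Step 2.} We find a column which contains many graphs. If $\{\rho<5L\varepsilon\}$ has area at least $\frac{1}{4} |M|$, the proposition follows from Lemma \ref{curved.part}. Otherwise, consider the frame $\partial_r$, $\partial_r+\partial_{\theta^1}$, $\partial_r+\partial_{\theta^2}$. By (\ref{outside}), it has a member $Y = \partial_r + a \cdot \partial_\theta$ such that
\[P = \{x \in M \cap \Omega_3: \rho(x) \geq 5L\varepsilon, \ |\langle Y,\nu \rangle| \geq c_1\}\]
has area at least $\frac{1}{6} |M|$. Here $c_1>0$ depends only on $r_0$. We replace the coordinate $\theta$ by $\theta-ra$. Then $Y = \partial_r$, and $G$ still acts by translations. The map $\theta$ has Jacobian at least $c$ on $P$. Hence we can find a value $\theta_0$ which is attained at distinct points $x_1,\dots,x_k \in P$, where $k \geq c \, |M|$.

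Let $D$ be the open disk of radius $4\ell_2$ around $\theta_0$, and let $Z = \{y \in \Omega_2: \theta(y) \in D\}$. Since $L$ is large, the almost flat disk $B(x_i,\sqrt{L} \, \varepsilon)$ is a graph in the $r$-direction whose slope is bounded independently of $L$. Therefore, the component $S_i$ of $M \cap Z$ through $x_i$ is a graph $r = h_i(\theta)$ over all of $D$, and $\rho>4L\varepsilon$ on $S_i$. These graphs are disjoint, and we may assume that $h_1<\dots<h_k$. On $Z$, we define
\[f(r,\theta) = \# \{i: h_i(\theta)<r\}.\]
As each $S_i$ is a component of $M \cap Z$, the function $f$ is locally constant on $M \cap Z$.

Suppose that $y=(r,\theta)$ and $\varphi_v y = (r,\theta+v)$ lie in $Z$, where $v \in \Lambda$ and $\theta,\theta+v \in D$. Assume first that $y \notin M$. If $S_i$ separates these two points, then it meets the arc $\varphi_{tv} y$ between them. The sheet at $y$ through the intersection point is a piece of the graph $B(x_i,\sqrt{L} \, \varepsilon)$. It is good, it separates $y$ from $\varphi_v y$, and it determines $i$. So (\ref{sup.mu}) implies
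\begin{equation}
\label{jump}
|f(\varphi_v y) - f(y)| \leq Cg\varepsilon^2.
\end{equation}
A small perturbation of $y$ changes the left hand side by at most $2$. Since $g\varepsilon^2 \geq c$, the estimate (\ref{jump}) also holds for $y \in M$.

\textit{Step 3.} We turn $f$ into a test function. Choose a smooth function $\omega_0: D \to [0,1]$ with compact support such that $|\nabla \omega_0| \leq C/\varepsilon$ and $\omega_0=1$ on the disk of radius $2\ell_2$ around $\theta_0$. Put $\omega = \omega_0 / \sum_{w \in \Lambda} \omega_0(\cdot+w)$. Then $\sum_w \omega(\cdot+w) = 1$, and the count of lattice points above gives $\sum_w |\nabla \omega(\cdot+w)| \leq C/\varepsilon$. On $M \cap \Omega_2$, we define
\[\tilde{f}(r,\theta) = \sum_{w \in \Lambda} \omega(\theta+w) \, f(r,\theta+w).\]
This function equals $0$ near $r=2r_0$ and $k$ near $r=\frac{\pi}{2}-2r_0$. It therefore extends by constants to a smooth $G$-invariant function on $M$. Since $f$ is locally constant on $M \cap Z$ and $\sum_w \nabla \omega(\cdot+w) = 0$, it follows from (\ref{jump}) that
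\[|\nabla^M \tilde{f}| \leq Cg\varepsilon \quad \text{on } M, \qquad |\tilde{f}-f| \leq Cg\varepsilon^2 \quad \text{on } M \cap Z.\]
Let $t$ be the mean value of $\tilde{f}$. We have $f=i-1$ on $S_i$ and $|S_i| \geq c\varepsilon^2$. Using (\ref{column}) and (\ref{poincare}), we obtain
\begin{align*}
\frac{k(k^2-1)}{12} \leq \sum_{i=1}^k (i-1-t)^2
&\leq Ckg^2\varepsilon^4 + C\varepsilon^{-2} \int_{M \cap Z} (\tilde{f}-t)^2 \\
&\leq Ckg^2\varepsilon^4 + Cg^2\varepsilon^2 \, |M|.
\end{align*}
Since $|M| \leq Ck$ and $g\varepsilon \geq c$, this gives $k \leq Cg\varepsilon$. Proposition \ref{second.minimum} follows. \\

\begin{proposition}
\label{first.minimum}
There is an absolute constant $c_0>0$ with the following property. If $G$ preserves the orientation of $M$ and $g\ell_1^2 \leq c_0$, then $|M| \leq Cg\ell_1$.
\end{proposition}

\textbf{Proof.}
We apply the results of Section 3 with $\varepsilon=\ell_1$ and with a shortest nonzero vector $v \in \Lambda$. The constants $c$ and $C$ in this proof do not depend on $c_0$. Let $e \in \mathbb{R}^2$ be a unit vector orthogonal to $v$. Then $\langle \Lambda,e \rangle = \tau\mathbb{Z}$, where $\tau = 4\pi^2/(p\varepsilon)$. Since $2\pi\mathbb{Z}^2 \subset \Lambda$, we have $\tau \leq 2\pi$. The formula $\sigma = \langle \theta,e \rangle$ defines a $G$-invariant map $\Omega_1 \to \mathbb{R}/\tau\mathbb{Z}$. We put $\delta = g\varepsilon/p$, so that $\delta \leq c_0 \tau$.

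\textit{Step 1.} We show that $E$ has small projections. Take a maximal $\varepsilon$-separated subset of the image of $E \cap \Omega_1$ in the flat manifold $\mathbb{R} \times \mathbb{R}^2/\Lambda$, and let $m$ be its cardinality. Since $v$ is a shortest vector, its preimage consists of $mp$ points of $E$ with mutual distances at least $c\varepsilon$ in $S^3$. By Lemma \ref{curved.part}, $E$ is covered by $Cg$ balls of radius $C\varepsilon$. Hence $m \leq Cg/p$. It follows that there are compact sets $I_1 \subset \mathbb{R}$ and $I_2 \subset \mathbb{R}/\tau\mathbb{Z}$ of measure at most $C\delta$ such that $U(y,20\varepsilon)$ is disjoint from $E$ for every $y$ in the open set
\[W = \{y \in \Omega_2: r(y) \notin I_1 \text{ or } \sigma(y) \notin I_2\}.\]

\textit{Step 2.} We show that
\begin{equation}
\label{confinement}
F \cap \{\rho \geq 4L\varepsilon\} \cap W = \emptyset.
\end{equation}
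If $c_0$ is small, then $W$ contains tori $\{r=\text{\rm const}\}$ of total volume at least $c$. Each component of a level set of $\sigma$ in $\Omega_2$ meets all of these tori, and $I_2$ is not the whole circle. Thus $W$ is connected. By Lemma \ref{oscillation}, $\mu$ is equal to a fixed integer on $W \setminus M$. By Lemma \ref{mean}, this integer is at most $Cc_0$, so it vanishes if $c_0$ is small.

Now let $x \in F$ satisfy $\rho(x) \geq 4L\varepsilon$, and let $y$ be obtained by moving $x$ slightly in the direction $-\nu_+(x)$. The sheet at $y$ through $x$ is good, and it separates $y$ from $\varphi_v y$. Therefore $\mu(y) \geq 1$. Since $W$ is open, we conclude that $x \notin W$. This proves (\ref{confinement}).

\textit{Step 3.} We estimate the area of $F$. Choose smooth functions $\psi_1$ on $\mathbb{R}$ and $\psi_2$ on $\mathbb{R}/\tau\mathbb{Z}$ such that $\psi_i'=1$ on $I_i$ and $|\psi_i| \leq C\delta$. Let $\eta: S^3 \to [0,1]$ be a fixed cutoff function which is supported in $\Omega_2$ and equals $1$ on $\Omega_3$. The vector field
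\[X = \eta \, \big ( \psi_1(r) \, \nabla r + \psi_2(\sigma) \, \nabla \sigma \big )\]
satisfies $|X| \leq C\delta$. The vectors $\nabla r$ and $\nabla \sigma$ are orthogonal and have length at least $1$. Using (\ref{confinement}), we obtain
\[\text{\rm div}_M X \geq \eta \, (|\nabla^M r|^2 + |\nabla^M \sigma|^2) - C\delta \geq \eta - C\delta\]
on $F \cap \{\rho \geq 4L\varepsilon\}$. Let $\zeta = \min \{1,(\frac{\rho}{L\varepsilon}-4)_+\}$ on $F$ and $\zeta=0$ elsewhere. Since $M$ is minimal, $\int_M \text{\rm div}_M (\zeta X) = 0$. Together with Lemma \ref{curved.part}, this gives
\[|F \cap \Omega_3 \cap \{\rho \geq 5L\varepsilon\}| \leq C\delta \, |M| + C\delta \int_M |\nabla^M \zeta| \leq Cc_0 \, (|M|+g\varepsilon).\]
Every other point of $M$ lies in $M \setminus \Omega_3$, in $\{\rho<5L\varepsilon\}$, or in $T_{2\varepsilon}$. By (\ref{outside}), Lemma \ref{curved.part}, and Proposition \ref{thin.part},
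\[|M| \leq \Big ( \frac{1}{2} + Cc_0 \Big ) \, |M| + Cg\varepsilon.\]
Taking $c_0$ small proves Proposition \ref{first.minimum}. \\

\section{Proofs of the main results}

\textbf{Proof of Theorem \ref{main.thm}.}
By Jordan's theorem, $\Gamma$ has an abelian subgroup whose index is bounded by an absolute constant. After a conjugation, this subgroup lies in $O(2) \times O(2)$. Let $G$ consist of those of its elements which belong to $T^2$ and preserve the orientation of $M$. Then $p = |G| \geq c \, |\Gamma|$.

If $g\ell_1^2 \leq c_0$, then Proposition \ref{first.minimum} and Hurwitz's theorem give $|M| \leq C\sqrt{g} \leq Cg^{3/2}/p$. Otherwise, (\ref{minima}) implies $\ell_2 \leq C\sqrt{g}/p$, and Proposition \ref{second.minimum} gives $|M| \leq Cg^{3/2}/p$. \\

\textbf{Proof of Theorem \ref{second.thm}.}
The given isometry is conjugate to $\varphi_v$ for some $v$ with $0<|v| \leq \sqrt{2} \, \varepsilon$. The group $G$ generated by $\varphi_{2v}$ preserves the orientation of $M$, and its lattice satisfies $\ell_1 \leq 3\varepsilon$. The assertion follows from Proposition \ref{first.minimum}. \\

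Let us verify that the two theorems are sharp. For $m \geq k$, the Lawson surface $\xi_{m,k}$ has genus $mk$, and it is invariant under the rotations through $\frac{2\pi}{m+1}$ in $\theta^1$ and $\frac{2\pi}{k+1}$ in $\theta^2$. It consists of $2(m+1)(k+1)$ copies of a disk bounded by the four arcs $\theta \in \{0,\frac{\pi}{m+1}\} \times \{0,\frac{\pi}{k+1}\}$ (see \cite{Lawson}). For almost every value in $(\frac{\pi}{6},\frac{\pi}{3})$, the level set of $r$ in this disk contains a curve which joins two of the four arcs, and so it has length at least $c/m$. The coarea formula gives $|\xi_{m,k}| \geq ck$. Up to a constant factor, this matches Theorem \ref{main.thm} for $m=k$, and it matches Theorem \ref{second.thm} for all $m \geq Ck$. \\

\textbf{Proof of Corollary \ref{space.forms}.}
The preimage of $\Sigma$ in $S^3$ is connected by Frankel's theorem. It has area $p \, |\Sigma|$ and genus $g = 1+\frac{1}{2} \, p \, |\chi|$, so $2 \leq g \leq p \, |\chi|$. The first statement follows from Theorem \ref{main.thm}. The second follows from Theorem \ref{second.thm} with $\varepsilon = 2\pi/p$. \\

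\textbf{Proof of Corollary \ref{genus.two}.}
Existence for $q \not\equiv \pm 1 \pmod p$ is Ketover's theorem \cite{Ketover}, and $L(p,p-1)$ is isometric to $L(p,1)$. Suppose, then, that there are surfaces $\Sigma_j \subset L(p_j,1)$ as in the statement with $p_j \to \infty$. As in \cite{Ketover}, we examine the limit of their lifts $M_j \subset S^3$. These have genus $p_j+1$, and their areas are bounded by Corollary \ref{space.forms}.

We identify $S^3$ with the unit quaternions in such a way that the deck group and the Hopf action are given by left multiplication. The Gauss map $N = x^{-1} \nu$ then descends to a map $\Sigma_j \to S^2$. After left translation, its differential is the sum of the shape operator and a rotation through a right angle. Its Jacobian is therefore $|1+\det A| = |K|$. Since $K \leq 1$, the Gauss--Bonnet theorem gives
\begin{equation}
\label{gauss.map}
\int_{\Sigma_j} |K| \leq \int_{\Sigma_j} (2-K) = 4\pi + o(1).
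\end{equation}

The curvature of $M_j$ is unbounded, because the genus tends to infinity while the area stays bounded. After passing to a subsequence, it blows up at some point of a Hopf fiber $O$. Point selection and rescaling produce a complete non-flat minimal surface in $\mathbb{R}^3$. By Fujimoto's theorem \cite{Fujimoto}, the Gauss map of such a surface omits at most four points. Hence the part of $\Sigma_j$ in any fixed neighborhood of the image of $O$ contributes at least $4\pi-o(1)$ to (\ref{gauss.map}). This cannot happen for two different fibers. Thus the curvature of $M_j$ is locally bounded in $S^3 \setminus O$.

A subsequence now converges smoothly, with finite multiplicity, to a properly embedded minimal surface in $S^3 \setminus O$. By (\ref{near.circle}), no area is lost at $O$, and in particular the limit is non-empty. It is invariant under the Hopf action. It therefore projects to a union of great circles in the base which are disjoint away from the point $O$. Two distinct great circles meet twice, so there is only one circle. In other words, $M_j$ converges as a varifold to a multiple of a Clifford torus $T$ which is a union of Hopf fibers.

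If the multiplicity is one, then Allard's theorem \cite{Allard} shows that the convergence is smooth everywhere, which is impossible. If it is at least two, then the normalized difference of the top and bottom graphs converges, by the Harnack inequality, to a positive solution of the Jacobi equation $\Delta u + 4u = 0$ on $T \setminus O$. However, $T \setminus O$ contains the complement of a Hopf fiber in $T$. This is a flat cylinder of width $\pi$, whose first Dirichlet eigenvalue is $1<4$. Hence no positive solution exists. This contradiction proves Corollary \ref{genus.two}.

\end{document}
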